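# The curve graph of every complex braid group is hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** González-Meneses and Marin attached a curve graph to every irreducible complex braid group and conjectured that it is Gromov hyperbolic. We prove the conjecture, without using the classification of reflection groups. The main step shows that the completed universal cover of a complex reflection arrangement complement is CAT(0), for the Euclidean metric and for a one-parameter family of Dunkl deformations of it. This includes a conjecture of Allcock.

## 1. Introduction

Let $W\subset U(V)$ be an irreducible finite complex reflection group of rank $n$. Let $X\subset V$ be the complement of its mirrors, and put $B=\pi_1(X/W)$ and $P=\pi_1(X)$.

González-Meneses and Marin [GM] define the *parabolic subgroups* of $B$ as the conjugates of the local groups $\pi_1((U\cap X)/W_p)$. Here $U$ is a small ball about $p\in V$, and $W_p$ is the stabilizer of $p$. The vertices of the *curve graph* $\Gamma$ are the irreducible parabolic subgroups other than $1$ and $B$. Two vertices are adjacent if they are nested, or if they commute and intersect trivially. For real $W$ this graph was introduced in [CGGW]. Both papers conjecture that it is hyperbolic.

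**Previous results.** Intersections of parabolic subgroups are parabolic, by [CGGW], [GM] and, for $G_{31}$, Garnier [Ga]. In rank two, $\Gamma$ has no edges [GM]. In higher rank, hyperbolicity was known for:

- type $A_n$, by Masur and Minsky [MM];
- type $B_n$, by Calvez and Cisneros [CC];
- $G(de,e,n)$ with $d>1$, by [GM, Theorem 1.4];
- groups with the same discriminant as one of these.

To my knowledge all other cases were open. They include $D_n$ for $n\ge4$, $G(e,e,n)$ for $e,n\ge3$, and twelve exceptional groups, among them $E_6,E_7,E_8$. For real $W$, Calvez and Wiest showed that $\Gamma$ has infinite diameter [CW].

**Theorem A.** *Let $W$ be any irreducible complex reflection group of rank at least $3$.*

1. *The graph $\Gamma$ is connected and Gromov hyperbolic.*
2. *Every element of $B$ either has a positive power that fixes a vertex, or acts loxodromically on $\Gamma$.*
3. *Loxodromic elements exist. In particular, $\Gamma$ has infinite diameter.*

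We prove two geometric theorems along the way.

**Theorem B.** *If $n\ge2$, then $\mathbb P(X)$ has a $W$-invariant complex hyperbolic metric for which the completion of the universal cover is CAT(−1).*

**Theorem C.** *For every finite complex reflection group, the completion of the universal cover of $X$ in the Euclidean metric is CAT(0).*

For Coxeter groups, Theorem C is Allcock's conjecture [Al, Conjecture 1.4]. Theorem C was known in rank two [PP1] and was open already in type $A_3$. In type $A$, Panov and Petrunin recently proved the weaker statement that there are no geodesic loops [PP2]. Allcock showed that his conjecture implies the Charney–Davis conjecture [CD, Conjecture 3] and the $K(\pi,1)$ conjecture for Artin groups. A proof of the latter was recently announced in [OA].

**Method.** Couwenberg, Heckman and Looijenga [CHL], generalizing work of Deligne–Mostow and Thurston, deform the Euclidean metric on $X$ through flat cone metrics. We show that, after a Moser-type isotopy, the unit spheres of these cones shrink monotonically to a point (§§3–4). A locally CAT(1) space that can be shrunk in this way is CAT(1) (§5). Just past the collapse, the metric on $\mathbb P(X)$ becomes complex hyperbolic (§6). Coning off its singular strata gives $\Gamma$ (§7).

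The argument of §5 builds on ideas of Alexander–Bishop [AB] and Bowditch [Bo1]. The idea of following short loops through a family of metrics appears, for a different family, in the postscript of [PP2].

## 2. Dunkl metrics

For each mirror $H$, let $\alpha_H$ be a unit linear form with kernel $H$, and let $\pi_H$ be the orthogonal projection onto $H^\perp$. By Schur's lemma, $\sum_H\pi_H=cI$ for some $c>0$. Let $E(x)=x$ be the Euler field, and set
$$\Omega=\sum_H\frac{d\alpha_H}{\alpha_H}\,\pi_H,\qquad \nabla=d-t\Omega,\qquad \beta=\beta(t)=1-tc,\qquad t_*=1/c .$$
The connection $\nabla$ on $TX$ is flat and torsion free. We have $\Omega(E)v=\Omega(v)E=cv$, so $\nabla E=\beta I$. We use the following result.

**Theorem** ([CHL, §3, in particular Theorem 3.1]). *For $n\ge2$ there is a smooth family of $W$-invariant, $\nabla$-parallel Hermitian forms $h=h_t$ on $TX$, defined for $t$ near $[0,t_*]$, with $h_0$ Euclidean. The form $h_t$ is positive definite for $0\le t<t_*$. At $t_*$ it is positive semidefinite with kernel $\mathbb CE$.*

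For $n=1$ take $h_t=|x|^{-2t}|dx|^2$. We write $\|v\|^2=h(v,v)$, and a dot denotes $\partial/\partial t$. Since $\Omega(E)=cI$,
$$h_{\lambda x}=|\lambda|^{-2tc}h_x\qquad(\lambda\in\mathbb C^*).\tag{1}$$

For $\beta\neq0$ put $\Phi=h(E,E)/\beta^2$. Then $\Phi(\lambda x)=|\lambda|^{2\beta}\Phi(x)$. If $M$ is a local parallel isometric trivialization of $TX$, the holomorphic map $F=M(E)/\beta$ satisfies $dF=M$ and $\Phi=\langle F,F\rangle$. Hence, for constant vectors $v$,
$$\partial_v\bar\partial_v\Phi=h(v,v),\qquad \partial_v^2\Phi=-\frac t\beta\,h(\Omega(v)v,E).\tag{2}$$

### The local model

Let $n\geq 2$ and $p\in V\setminus0$. Decompose $W_p=W_1\times\dots\times W_m$ into irreducible reflection groups. Correspondingly $V=L\oplus V_1\oplus\dots\oplus V_m$, where $L$ is the fixed space. Objects attached to $W_i$ carry the index $i$.

Some mirror not containing $p$ does not contain $V_i$, since otherwise $V_i$ would be $W$-invariant. Thus $1\le c_i<c$. We only consider $t\ge0$ small enough that all the numbers $\beta_i=1-tc_i$ are positive. This range extends past $t_*$.

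**Lemma 2.1.** *Near $p$ there are $W_p$-equivariant holomorphic coordinates $\Psi_t=(y,w_1,\dots,w_m)$, centred at $p$ and holomorphic in $t$, with $d\Psi_t(p)=I$, in which*
$$\nabla=d-t\sum_i\Omega^i,\qquad h=h_L\oplus\bigoplus_i a_ih^i,\qquad E=\Big(p+\beta y,\ \frac\beta{\beta_1}w_1,\dots,\frac\beta{\beta_m}w_m\Big).$$
*Here $h_L$ is a constant Hermitian form on $L$ and the $a_i$ are real numbers, all smooth in $t$.*

*Proof.* Let $e$ be the Euler field centred at $p$. Consider a flat connection $D=d+\sum_{H\ni p}A_H\,d\alpha_H/\alpha_H+\vartheta$ on a trivial bundle, with the $A_H$ constant and $\vartheta$ holomorphic. Suppose that $A=\sum A_H$ has no negative integer eigenvalue. We claim that every vector $s_0$ killed by all the $A_H$ is the value at $p$ of a unique parallel holomorphic section.

Indeed, the Frobenius method gives a unique convergent solution of $D_es=0$ with constant term $s_0$. The form $\Theta=Ds$ satisfies $\iota_e\Theta=0$ and $D\Theta=0$, so $(\mathcal L_e+A+\vartheta(e))\Theta=0$. Its lowest homogeneous term would have degree $j\ge1$ and be killed by $j+A$. Hence $\Theta=0$.

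Apply the claim to $\operatorname{End}(TV)$. This gives a parallel endomorphism $\Pi$ with $\Pi(p)=I-t\sum_{H\ni p}\pi_H$. Then apply it to the flat connection $(Z,f)\mapsto(\nabla Z-f\Pi,df)$, with $s_0=(0,1)$. In both cases the eigenvalues of $A$ lie in $(-1,1)$. We obtain a $W_p$-invariant holomorphic vector field $Z$ with $\nabla Z=\Pi$ and $Z(p)=0$. Its linear part is $e$.

Since $\nabla Z$ is parallel, the flow of $Z$ preserves $\nabla$. Poincaré's linearization theorem gives unique coordinates $\Psi_t$, tangent to the identity, in which $Z$ is the Euler field. They are equivariant, so they preserve the mirrors. In these coordinates $\nabla$ is invariant under dilations. It therefore equals its scaling limit at $p$, which is $d-t\sum\Omega^i$.

For the other two formulas we may assume $t>0$, by continuity. The loop $w_i\mapsto e^{\mathrm i\theta}w_i$ has holonomy $e^{2\pi\mathrm i tc_i}\ne1$ on $V_i$ and trivial holonomy on the other summands. So the summands are $h$-orthogonal, and every parallel vector field is a constant in $L$. Applying the latter fact to $E-(\beta y,(\beta w_i/\beta_i)_i)$ gives the formula for $E$.

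It remains to see that a parallel endomorphism $R$ of $TX_i$, defined near $0$, is scalar. This is clear in rank one. Otherwise, in the coordinates just constructed at a generic point of a mirror, $R$ is block diagonal and constant. So it extends across such points, and then everywhere by Hartogs' theorem. It is constant along rays because $\Omega^i(E_i)$ is scalar, hence it is constant. It then commutes with the $\pi_H$, so it is scalar. ∎

In these coordinates
$$\Phi=h_L(y+p/\beta,\;y+p/\beta)+\sum_i a_i\Phi^i(w_i).\tag{3}$$
By induction on the rank, $\Phi$ extends continuously to $V\setminus0$, and it is positive there when $t<t_*$.

**Lemma 2.2.** *At $t=t_*$ we have $a_i>0$, and $h_L$ is positive semidefinite with kernel $\mathbb Cp$. As $t\to t_*$, we have $h_L(\cdot,p)=O(\beta)$, and $h_L(p,p)/\beta$ has a positive limit. For $t$ slightly larger than $t_*$, the form $h$ has signature $(n-1,1)$ and $\Phi<0$ on $V\setminus0$.*

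*Proof.* At $t_*$ we have $E=(p,0)$. This gives the first assertion and the bound on $h_L(\cdot,p)$. By (3), $\Phi_t-\Phi_t(p)$ converges uniformly near $p$ as $t\to t_*$. This holds for every $p\ne0$.

The limit of $h_L(p,p)/\beta$ exists and is nonnegative. If it were zero, $\Phi_t(p)$ would converge. By connectedness, $\Phi_t$ would then converge locally uniformly on $V\setminus0$. The limit would be a continuous $\mathbb C^*$-invariant plurisubharmonic function with Levi form $h_{t_*}\neq0$. This contradicts the maximum principle on $\mathbb P(V)$.

Finally, $\Phi=\beta^{-2}h_L(p,p)+O(1)$ near $p$. The last assertion follows by compactness of the unit sphere. ∎

### Estimates near the mirrors

Let $t<t_*$. Define an endomorphism field $T$ by $\dot h=h(T\,\cdot,\cdot)$, and put
$$\omega=\sum_H\frac{d\alpha_H}{\alpha_H},\qquad \Lambda=1+\sum_H\big|\log|\alpha_H|\big|.$$
Adjoints $A^*$ and dual vectors $\eta^\sharp$ are taken with respect to $h$.

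**Lemma 2.3.** *The following hold uniformly for $t$ in a compact subset of $[0,t_*)$ and for bounded $x\in X$. In (a) and (b), the given tensor fields are polynomial and $W$-invariant.*

(a) *$\|S\|=O(1)$ for every tensor field $S$ with at most one contravariant index.*

(b) *$\omega(\eta^\sharp)=O(1)$ and $\omega(A^*\theta)=O(1)$, for every $1$-form $\eta$, endomorphism field $A$ and vector field $\theta$.*

(c) *$\|T\|+|\omega(TE)|=O(\Lambda)$.*

*Proof.* We use induction on $n$. We may assume that the tensors have homogeneous coefficients, of degrees $d_S,d_\eta,d_A,d_\theta$. Invariant vector fields and $1$-forms vanish at $0$.

By (1), $\|S\|$ is homogeneous of degree $d_S+(k-j)tc\ge0$, where $S$ has $k$ covariant and $j\le1$ contravariant indices. The quantities in (b) have degrees $d_\eta-1+2tc\geq 0$ and $d_A+d_\theta-1\ge0$. Also $T_{\lambda x}=T_x-2c\log|\lambda|\,I$. So it suffices to prove the estimates near each $p\ne0$. They are trivial for $p\in X$, which settles $n=1$.

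Otherwise use Lemma 2.1. In those coordinates $\omega=\sum\omega_i+\eta_0$, with $\eta_0$ holomorphic and $W_p$-invariant. Holomorphic germs are generated over invariant germs by finitely many polynomials. By averaging, each $W_p$-invariant holomorphic tensor is therefore a finite sum of terms
$$f\,S_0\otimes S_1\otimes\dots\otimes S_m .$$
Here $f$ is holomorphic, $S_0$ is constant on $L$, and $S_i$ is a $W_i$-invariant polynomial tensor on $V_i$. The parameter $t$ can be included in $f$. By induction, (a) holds for all such holomorphic tensors.

For (b), the contribution of $\eta_0$ is bounded by (a), and $\omega_i(\eta^\sharp)$ is bounded by induction. The terms of $A$ that contribute to $\omega_i(A^*\theta)$ have the form $fA_i$ or $f\,\theta'\otimes\eta_i$, with $\theta'$ tangent to another factor. Up to bounded coefficients, they contribute terms $\omega_i(A_i^*\theta_i)$ and $h(\theta,\theta')\,\omega_i(\eta_i^\sharp)$. These are bounded. Thus (b) also holds for all $W_p$-invariant holomorphic tensors.

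For (c), the field $\dot\Psi\circ\Psi^{-1}$ is holomorphic and invariant, hence tangent to the mirrors. So its covariant derivative $A$ is holomorphic and invariant. Differentiating the formula for $h$ gives
$$T=T^{\rm mod}+A+A^*,\qquad T^{\rm mod}=h_L^{-1}\dot h_L\oplus\bigoplus_i\big(T^i+\dot a_i/a_i\big).$$
By induction, by (a), and by the formula for $E$, the contribution of $T^{\rm mod}$ is $O(\Lambda)$. The norm $\|A\|$ is bounded by (a), and $\omega(A^*E)$ by (b). Finally, $\omega(AE)$ is bounded because $AE$ is holomorphic and tangent to the mirrors. ∎

## 3. The main inequality

**Proposition 3.1.** *For $0\le t<t_*$ and every tangent vector $v$,*
$$|h(\Omega(v)v,E)|\le c\,h(v,v).$$

*Proof.* Equality holds when $n=1$. Let $n\ge2$. By continuity we may assume that $t>0$, that $v\in X$, and that the line $z\mapsto x+zv$ meets no intersection of two mirrors. Call the parameters $z_H$ at which it meets the mirrors *poles*. Restrict $\Phi$ to the line and put
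$$\rho(z)=h_{x+zv}(v,v)=\Phi_{z\bar z}.$$
By (2), we must prove
$$|\Phi_{zz}|\le\frac{1-\beta}\beta\,\rho.\tag{4}$$

By Lemma 2.1, $\rho\asymp|z-z_H|^{-2t}$ near a pole, and $\Phi_{z\bar z}=\rho$ holds on $\mathbb C$ in the sense of distributions. By homogeneity, $\rho$ and $\Phi_{zz}$ are $O(|z|^{2\beta-2})$ at infinity. The same two observations give a constant $\varepsilon_0>0$ with
$$h_{x+zv}(w,w)\ge\varepsilon_0(1+|z|)^{2\beta-2}|w|^2\qquad(w\in V).\tag{5}$$

**Step 1.** We show that $\rho$ is superharmonic for the fractional Laplacian $(-\Delta)^\beta$. That is, if $a$ is not a pole, then
$$\lim_{\varepsilon\to0}\int_{|z-a|>\varepsilon}\frac{\rho(z)-\rho(a)}{|z-a|^{2+2\beta}}\,dA\le0.\tag{6}$$

Translate so that $a=0$, and let $U$ be the complement in $\mathbb C$ of $0$ and the poles. On the bundle $U\times V$, the metric $k=|z|^{-2\beta}h$ has the flat Chern connection $D=\nabla-\beta\,dz/z$. For a square-integrable $V$-valued $1$-form $\eta$, put
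$$q(\eta)=\frac{\mathrm i}2\int_U k(\eta\wedge\eta)=\|\eta^{1,0}\|_{L^2}^2-\|\eta^{0,1}\|_{L^2}^2 .$$

There is no nonzero square-integrable holomorphic form $w(z)\,dz$. Indeed, (5) would give $\int|w|^2(1+|z|)^{-2}dA<\infty$. This forces $w$ first to be entire and then to vanish. By Weyl's lemma, the forms $D^{1,0}f$ with $f\in C_c^\infty(U,V)$ are therefore dense among square-integrable $(1,0)$-forms.

If $\eta$ is smooth, square integrable and $D$-closed, Stokes' theorem gives
$$q(\eta)=q(\eta-Df)\le\|\eta^{1,0}-D^{1,0}f\|_{L^2}^2$$
for all such $f$. Hence $q(\eta)\le0$.

Since $0<\beta<1$, the equation $Ds=v\,dz/z$ has a power series solution near $0$, with $s(0)=-v/\beta$. Take a cutoff function $\chi$ of small support, equal to $1$ near $0$, and set
$$\eta=v\,dz/z-D(\chi s).$$
This form is closed and vanishes near $0$. It is square integrable, since its squared norm is $O(|z-z_H|^{-2t})$ at the poles and $O(|z|^{-4})$ at infinity.

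On a disc containing the support of $\chi$, we have $v\,dz/z=Ds$ and $\eta=D((1-\chi)s)$. For small $\varepsilon$, Stokes' theorem therefore gives
$$\int_{|z|>\varepsilon}\frac{\rho\,dA}{|z|^{2+2\beta}}-q(\eta)=-\frac12\int_0^{2\pi}k(s,v)\big|_{z=\varepsilon e^{\mathrm i\theta}}\,d\theta=\frac\pi\beta\,\varepsilon^{-2\beta}\big(\rho(0)+O(\varepsilon^2)\big).$$
Since $\int_{|z|>\varepsilon}|z|^{-2-2\beta}dA=\pi\varepsilon^{-2\beta}/\beta$, the limit in (6) equals $q(\eta)\le0$.

**Step 2.** We use the Riesz representation theorem [La, Ch. I, §6]. It says that a smooth nonnegative function on $\mathbb C$ which tends to zero at infinity and satisfies (6) everywhere equals $|z|^{2\beta-2}*\nu$ for a positive measure $\nu$.

Choose smooth, concave, nondecreasing functions $\chi_j$ with $\chi_j(r)=r$ for $r\le j$ and $\chi_j$ constant for $r\ge2j$. Then $\rho_j=\chi_j\circ\rho$ is smooth on $\mathbb C$. It satisfies (6) away from the poles by concavity, and at the poles because it is maximal there. So $\rho_j=|z|^{2\beta-2}*\nu_j$ with $\nu_j\ge0$. Put
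$$G_j=\frac{\beta-1}{\beta}\Big(\frac{\bar z}z\,|z|^{2\beta-2}\Big)*\nu_j .$$
The two kernels are $\beta^{-2}\partial_z\partial_{\bar z}|z|^{2\beta}$ and $\beta^{-2}\partial_z^2|z|^{2\beta}$. Hence
$$\partial_{\bar z}G_j=\partial_z\rho_j,\qquad |G_j|\le\frac{1-\beta}\beta\rho_j\le\frac{1-\beta}\beta\rho .$$

Take a weak-\* limit of a subsequence of $G_j/\rho$ in $L^\infty$. This gives a function $G$ with $|G|\le\frac{1-\beta}\beta\rho$ and $\partial_{\bar z}G=\partial_z\rho$. The distribution $\Phi_{zz}-G$ is then an entire function that tends to zero at infinity. It vanishes, which proves (4). ∎

Near $t_*$ there is a stronger bound for vectors orthogonal to $E$.

**Lemma 3.2.** *Let $n\ge2$. There is a constant $C$ such that, for $t<t_*$ close to $t_*$ and $h(v,E)=0$,*
$$|h(\Omega(v)v,E)|\le C\beta\,h(v,v).$$

*Proof.* By homogeneity and compactness it suffices to work in one chart of Lemma 2.1. Let $|\cdot|_1$ be the norm given by the Euclidean metric on $L$ and the metrics $h^i$. By Lemmas 2.1 and 2.2,
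$$|h(w,E)|\le C\beta|w|_1\ \text{ for all }w,\qquad h(E,E)\asymp\beta.\tag{7}$$

We have $t\Omega=t\sum\Omega^i+S$, where $S$ is the difference of the trivial connections of the two coordinate systems. It is a $W_p$-invariant holomorphic tensor. Since $t_*<1/c_i$, Lemma 2.3(a) for the groups $W_i$, with the decomposition used in its proof, gives $|S(v,v)|_1\le C|v|_1^2$. By Proposition 3.1 for $W_i$,
$$|h(\Omega^i(v_i)v_i,E)|\le a_i\frac{\beta}{\beta_i}c_i\,h^i(v_i,v_i).$$
Thus $|h(\Omega(v)v,E)|\le C\beta|v|_1^2$ for all $v$.

Fix a complement $L'$ of $\mathbb Cp$ in $L$. Write $v=\lambda E+v'$ with $v'\in L'\oplus\bigoplus V_i$. By Lemma 2.2, $h(v',v')\asymp|v'|_1^2$. If $h(v,E)=0$, then (7) gives $|\lambda|\le C|v'|_1$. So, for small $\beta$,
$$h(v,v)=h(v',v')-|\lambda|^2h(E,E)\asymp|v'|_1^2\asymp|v|_1^2 .\qquad∎$$

## 4. A contracting flow

Let $n\ge2$ and $0\le t<t_*$. Since $\nabla(E/\beta)=I$, the manifold $(X,h_t)$ is the Riemannian cone over $S_t=\{x\in X:\Phi_t(x)=1\}$.

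**Proposition 4.1.** *There are diffeomorphisms $S_0\to S_t$ for which the pulled-back metrics $g_t$ satisfy*
$$\frac{\beta(t)^2}{\beta(s)^2}\,g_s\le g_t\le g_s\quad(s\le t),\qquad g_t\le C\beta(t)\,g_0 .$$

*Proof.* Consider the time-dependent vector field on $X$
$$\xi=-\frac1{2\beta}TE-\frac c{\beta^2}E .$$

Choose the local isometries $F_t$ of §2 smoothly in $t$. At a fixed time, use $u=F_t$ as a coordinate, so that $E=\beta u$. Write $\dot F=Z(u)$, with $Z$ holomorphic. Differentiating the identities $h=|dF|^2$, $EF=\beta F$ and $\nabla dF=0$ in $t$ gives
$$T=Z'+Z'^*,\qquad Z'u=Z-\frac c\beta u,\qquad Z''(v,v)=-\Omega(v)v .$$
Along a trajectory $x_t$ of $\xi$, the velocity of $F_t(x_t)$ is therefore
$$\zeta=Z+\xi=\tfrac12(Z'-Z'^*)u=\tfrac12\Big(Z-Z'^*u-\frac c\beta u\Big).$$

The first expression for $\zeta$ shows that $\operatorname{Re}\langle\zeta,u\rangle=0$. So $\Phi_t(x_t)$ is constant. Differentiating the second shows that a tangent vector $v$ transported by the flow satisfies
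$$\frac d{dt}\|v\|^2=2\operatorname{Re}\langle d\zeta(v),v\rangle=\frac1\beta\Big(\operatorname{Re}h(\Omega(v)v,E)-c\|v\|^2\Big).\tag{8}$$

Next we show that the flow exists, in both directions, on every compact interval in $[0,t_*)$. Since $\Phi_t(x_t)$ is constant, $x_t$ stays in a compact subset of $V\setminus0$. Put $f=\log|\prod_H\alpha_H(x_t)|$. By Lemma 2.3(c),
$$|df/dt|\le|\omega(\xi)|=O(\Lambda)=O(1+|f|).$$
By Gronwall's inequality $f$ stays bounded, so $x_t$ stays away from the mirrors. The flow thus gives diffeomorphisms $S_0\to S_t$.

By Proposition 3.1, the right side of (8) lies between $-2c\|v\|^2/\beta$ and $0$. As $\dot\beta=-c$, this gives the first two inequalities.

A vector tangent to $S_t$ has the form $v=v_0+\mathrm i\lambda E$, with $\lambda$ real and $h(v_0,E)=0$. Then
$$h(\Omega(v)v,E)=h(\Omega(v_0)v_0,E)-c\lambda^2h(E,E).$$
By Lemma 3.2 and (8), $\frac d{dt}\|v\|^2\le(C-c/\beta)\|v\|^2$ for $t$ near $t_*$. Integration gives the last inequality. ∎

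## 5. The cones are CAT(0)

All homotopies of paths in this section fix the endpoints. The first lemma is essentially in [AB]. It needs no local compactness.

**Lemma 5.1.** *In a complete, locally CAT(1) length space, every path $\alpha$ of length $\ell<\pi$ is homotopic, through paths of length at most $\ell$, to a local geodesic $\operatorname{str}\alpha$. The operation $\operatorname{str}$ fixes local geodesics and is constant on homotopies through paths of length less than $\pi$.*

*Proof.* We use the no-conjugate-point theorem and its proof by "patchwork along a curve" [AKP, section "Space of geodesics"]. These identify the local geodesics near a given one of length less than $\pi$ with geodesics in a CAT(1) space.

Consider the local geodesics of length less than $\pi$ that start at $\alpha(0)$, with the uniform metric. It follows that their endpoint map is a local homeomorphism. Locally, the length is a $1$-Lipschitz function of the endpoint. The geodesic itself is a Lipschitz function of the endpoint, with a constant depending only on an upper bound, less than $\pi$, for its length.

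So $\alpha$ lifts to a continuous family $\gamma_s$ of local geodesics from $\alpha(0)$ to $\alpha(s)$, with $\gamma_0$ constant and $\gamma_s$ no longer than $\alpha|_{[0,s]}$. The Lipschitz bound and completeness supply the limits needed to continue the lift. Put $\operatorname{str}\alpha=\gamma_1$. The required homotopy consists of $\gamma_s$ followed by $\alpha|_{[s,1]}$. The remaining assertions are uniqueness of lifts and the monodromy theorem. ∎

**Lemma 5.2.** *Let $d_t$, for $0\le t<t_*$, be complete, locally CAT(1) length metrics on a simply connected space. Suppose that*
$$\frac{\beta(t)}{\beta(s)}d_s\le d_t\le d_s\quad(s\le t),\qquad d_t\le C\sqrt{\beta(t)}\,d_0 .$$
*Then every $d_s$ is CAT(1).*

*Proof.* Take two paths with the same endpoints and with $d_s$-lengths at most $\ell<\pi$. Call $t\ge s$ *good* if the paths are homotopic through paths of $d_t$-length less than $\pi$.

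By simple connectivity and polygonal approximation, they are homotopic through paths of bounded $d_0$-length. So every $t$ close to $t_*$ is good.

Let $t$ be good. Both paths have $d_t$-length at most $\ell$. By Lemma 5.1 they have the same straightening, so they are homotopic through paths of $d_t$-length at most $\ell$. Hence every $t'\in[s,t]$ with $\beta(t')/\beta(t)<\pi/\ell$ is good. After finitely many such steps, $s$ is good.

Thus two points at $d_s$-distance less than $\pi$ are joined by exactly one local geodesic of length less than $\pi$, and it is minimizing. It varies continuously with its endpoints, by the no-conjugate-point theorem. Alexandrov's patchwork theorem [BH, II.4.9] shows that $d_s$ is CAT(1). ∎

**Theorem 5.3.** *For $0\le t<t_*$, the completion $Y$ of the universal cover $\tilde X$ of $(X,h_t)$ is CAT(0).*

*Proof.* The space $Y$ is the Euclidean cone over the completion $\Sigma_t$ of the universal cover of $S_t$. By Berestovskii's theorem [BH, II.3.14], we must show that $\Sigma_t$ is CAT(1). For $n=1$ it is a line. Let $n\ge2$ and use induction.

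Fix $p\ne0$, and let $U$ be a small ball about $p$ in the product metric of Lemma 2.1. The inclusion of $U\cap X$ into the complement of the mirrors through $p$ is a homotopy equivalence, and it factors through $X$. So $\pi_1(U\cap X)$ injects into $P$. Each component of the preimage of $U\cap X$ in $\tilde X$ is therefore a universal cover. Its completion is a ball about the apex of $L\times\prod Y_i$.

A Cauchy sequence in $\tilde X$ whose projection accumulates at $p$ eventually lies in one such component and converges to its apex. Hence every point of $Y$ other than the apex has a neighbourhood of this form. By induction these neighbourhoods are CAT(0). So $\Sigma_t$ is locally CAT(1).

Small balls in $\Sigma_t$ are thus contractible. Consequently every loop is homotopic to a nearby loop in the dense smooth part, which is simply connected. So $\Sigma_t$ is simply connected.

The diffeomorphisms of Proposition 4.1 lift to the universal covers and extend to the completions. Lemma 5.2 now applies. ∎

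Taking $t=0$, and taking products for reducible groups, proves **Theorem C**.

## 6. Proof of Theorem B

Fix $t$ slightly larger than $t_*$, as in Lemma 2.2. The potential $-\log(-\Phi)$ defines a $W$-invariant Kähler metric on $\mathbb P(X)$, locally isometric to complex hyperbolic space. Let $(Q,d)$ be the completion of its universal cover $\tilde X/\mathbb C$.

**Charts.** Given $[p]\in\mathbb P(V)$, scale $p$ so that $\Phi(p)=-1$. In the coordinates of Lemma 2.1, the slice $h_L(y,p)=0$ is a chart for $\mathbb P(V)$. Since $h_L(p,p)<0$, the form $h$ is positive definite on this slice.

The local fundamental group of the slice injects into $P$, as in §5. It also injects into $\pi_1(\mathbb P(X))=P/\langle\tau\rangle$, because the full twist $\tau$ winds once around the mirrors that miss $p$. So each $q\in Q$ over $[p]$ has a neighbourhood $N_q$ identified with a ball about the apex $o$ of a cone
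$$K=\mathbb C^k\times\prod Y_i .$$
By Theorem 5.3, the cone metric $d_K$ is CAT(0). Write $|u|=d_K(o,u)$. By (3), the metric of $Q$ has potential $-\log(1-|u|^2)$ in this chart.

**A distance formula.** Let $R_\theta$ be the isometric flow on $K$ generated by $\mathrm i$ times the radial field. Put
$$\langle u,v\rangle=\tfrac12\big(|u|^2+|v|^2-d_K(u,v)^2\big).$$
On $\mathbb C\times K$ define $[(a,u),(b,v)]=\operatorname{Re}(a\bar b)-\langle u,v\rangle$. On a small ball $K_\varepsilon=\{|u|\le\varepsilon\}$, set
$$u^\theta=\frac{(e^{\mathrm i\theta},R_\theta u)}{\sqrt{1-|u|^2}},\qquad \cosh\delta(u,v)=\max_{|\theta|\le\pi/2}\,[u^0,v^\theta].$$
The maximum is at least $1$, and every maximizer satisfies $|\theta|\le3\varepsilon$. We show that $\delta$ is a CAT(−1) metric and that it agrees with $d$ near $o$.

**Step 1: comparison at the apex.** The numerator of $[u^0,v^\theta]$ is
$$\cos\theta-\tfrac12(|u|^2+|v|^2)+\tfrac12d_K(u,R_\theta v)^2 .$$
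Since $d_K(u,R_\theta v)\le d_K(u,v)+\varepsilon|\theta|$, its maximum exceeds its value at $\theta=0$ by $O(\varepsilon^2d_K(u,v)^2)$. The denominator differs from $1-\frac12(|u|^2+|v|^2)$ by
$$\tfrac12\Big(\sqrt{1-|u|^2}-\sqrt{1-|v|^2}\Big)^2=O(\varepsilon^2d_K(u,v)^2).$$
This gives the first of the following estimates on $K_\varepsilon$. The second is immediate from the potential.
$$\delta=(1+O(\varepsilon^2))\,d_K,\qquad d=(1+O(\varepsilon^2))\,d_K.\tag{9}$$

**Step 2: $\delta$ is CAT(−1).** Let $\ell=\delta(u,v)>0$, with maximizer $\theta$. Let $\mu$ be the midpoint of $u^0$ and $v^\theta$ in $\mathbb C\times K$. By the law of cosines in a cone,
$$[u^0,\mu]=[v^\theta,\mu]=[\mu,\mu]=\cosh^2(\ell/2).$$
Hence $\mu=\cosh(\ell/2)\,m^\psi$ for some $m$ and some $\psi$ between $0$ and $\theta$. Comparing first coordinates shows that $m\in K_\varepsilon$. The display also gives $\delta(u,m),\delta(v,m)\ge\ell/2$.

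The CAT(0) inequality says that $\langle x,\cdot\rangle$ is concave along geodesics of $K$. So $2[x^\phi,\mu]\le[x^\phi,u^0]+[x^\phi,v^\theta]$ for all $x\in K_\varepsilon$ and all $\phi$. Choose $\phi$ to be optimal relative to $m^\psi$. All phase differences are then at most $6\varepsilon$, and we obtain
$$2\cosh(\ell/2)\cosh\delta(x,m)\le\cosh\delta(x,u)+\cosh\delta(x,v).$$
Taking $x=u$ and $x=v$ shows that $\delta(u,m)=\delta(v,m)=\ell/2$.

Iterating gives points $\gamma(s)$, for dyadic $s/\ell\in[0,1]$, with
$$\cosh\delta(x,\gamma(s))\le\frac{\sinh(\ell-s)\cosh\delta(x,u)+\sinh(s)\cosh\delta(x,v)}{\sinh\ell}.\tag{10}$$
If $\delta(x,u)+\delta(x,v)<\ell$, the right side would be less than $1$ near $s=\delta(x,u)$, which is impossible. So $\delta$ is a metric. It is complete by (9), and $\gamma$ extends to a geodesic. Inequality (10) forces this geodesic to be unique, and it is exactly the CAT(−1) comparison inequality.

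**Step 3: $\delta=d$ near $o$.** We claim that $\delta(u,v)/d(u,v)\to1$ as $u,v\to u_0$, for every $u_0\in K_\varepsilon$. For $u_0=o$ this is (9).

In general, Lemma 2.1 and (3) identify a neighbourhood of $u_0$ with a neighbourhood of a point $(z_0,o)$ in a cone $\mathbb C^j\times K'$ of the same kind. The identification preserves $d_K$, the function $|\cdot|$, and the local $\mathbb C$-action by dilations and the $R_\theta$. Moreover $[u_0^0,u_0^\theta]\le\cos\theta$, so the maximizers for $(u,v)$ tend to $0$ as $u,v\to u_0$.

Thus, near $u_0$, both $d$ and $\delta$ are determined by the pairing $[\cdot,\cdot]$ and the local $\mathbb C$-action on $\mathbb C^{1,j}\times K'$. These data are invariant under $U(1,j)$. An element of this group moves $u_0^0$ to $(1,0,o)$. The claim then follows from (9) for the cone $\mathbb C^j\times K'$.

Curves in $K_\varepsilon$ therefore have the same length for $d$ and for $\delta$. Both are length metrics, so they agree near $o$.

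Hence $Q$ is locally CAT(−1). It is complete, and it is simply connected by the argument of §5. By the Cartan–Hadamard theorem [BH, II.4.1] it is CAT(−1). ∎

**Geodesics in $Q$ extend to lines.** By the local description in Step 3, the orbits of $R_\theta$ are local geodesics in the CAT(1) link of $K$. So $\langle u,R_\pi u\rangle=-|u|^2$, and
$$\cosh\delta(u,R_\pi u)\ge\frac{1+|u|^2}{1-|u|^2}=\cosh\big(2\delta(o,u)\big).$$
Thus every geodesic extends locally through every point. By completeness it extends to a line.

## 7. Proof of Theorem A

The group $B$ acts isometrically on $Q$. The $P$-orbits are the fibres of $Q\to\mathbb P(V)$. By compactness of $\mathbb P(V)$, the action is cobounded, and there is $\varepsilon>0$ such that every ball of radius $3\varepsilon$ lies in some chart $N_q$.

Let $q$ lie over $[p]$, and let $U$ be a small ball about $p$. Choose a component of the preimage of $U\cap X$ in $\tilde X$ whose image in $Q$ accumulates at $q$. Let $B_q\subset B$ be its stabilizer. By definition, the groups $B_q$ are exactly the proper parabolic subgroups. From the charts we see that $B_q$ fixes $q$, and that
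$$B_{q'}\subset B_q\quad(q'\in N_q),\qquad \operatorname{Stab}_P(q)=(B_q\cap P)\langle\tau\rangle .$$
Also, an element $g\in P$ with $gN_q\cap N_q\ne\emptyset$ fixes $q$.

We use these facts from [GM, §2]:

- A parabolic subgroup is generated by braided reflections and is the direct product of its irreducible factors.
- An irreducible parabolic subgroup contained in it lies in one of the factors.
- Nested parabolic subgroups of equal rank are equal.

In particular, the vertices contained in a given $B_q$ form a set of diameter at most $3$ in $\Gamma$.

**Lemma 7.1.** *For a vertex $A$ of $\Gamma$, the set $C_A=\{q:A\subset B_q\}$ is the fixed set of $A$. It is nonempty, closed and convex. If $A$ and $A'$ are adjacent, then $C_A\cap C_{A'}\ne\emptyset$.*

*Proof.* We show that a braided reflection $\sigma$ fixing $q$ lies in $B_q$. Let $H$ be its mirror. Some power $\sigma^e\in P$ has class $[H]$ in $H_1(X)$, the free abelian group on the mirrors. Write $\sigma^e=b\tau^k$ with $b\in B_q\cap P$.

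The class of $\tau$ is the sum of all the mirrors, and the class of $b$ involves only mirrors through $p$. At least two mirrors miss $p$, since $\sum|\alpha_H(p)|^2=c|p|^2$ and $c>1$. Hence $k=0$ and $p\in H$. So the image of $\sigma$ lies in $W_p$, and $\sigma=b'\tau^j$ with $b'\in B_q$. The same homology computation gives $j=0$.

Thus $C_A$ is the fixed set of $A$, so it is closed and convex. The last assertion is clear for nested subgroups. If $A$ and $A'$ commute, then $A'$ preserves $C_A$. The projection of a point of $C_{A'}$ to $C_A$ is then fixed by both groups. ∎

By the choice of $\varepsilon$:

(∗) The vertices $A$ for which $C_A$ meets a given ball of radius $3\varepsilon$ form a set of diameter at most $3$.

The union of the $C_A$ is the singular set of $Q$, that is, the set of points over the mirrors. Let $r(q)$ be the distance from $q$ to this set, and put
$$\psi(q)=\{A: d(q,C_A)<r(q)+\varepsilon\}.$$
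These sets are nonempty and depend equivariantly on $q$. We have $A\in\psi(q)$ for $q\in C_A$. If $d(q,q')<\varepsilon/2$ and $A\in\psi(q')$, then
$$d(q,C_A)<r(q)+2\varepsilon.\tag{11}$$

**Connectedness.** Since $n\ge3$, the union of the mirrors in $\mathbb P(V)$ is connected and contains a line. Choose a connected open neighbourhood $O$ of this union over which $r<\varepsilon$. Then $O$ contains a generic line. By the Zariski–Lefschetz theorem, $\pi_1(O\cap\mathbb P(X))$ surjects onto $\pi_1(\mathbb P(X))$. So the preimage of $O$ in $Q$ is connected.

By (∗) and (11), $\psi$ maps this preimage into one component of $\Gamma$. The preimage contains every $C_A$, so $\Gamma$ is connected.

**The map $\psi$ is coarsely Lipschitz.** If $r(q)>0$, the open ball of radius $r(q)$ about $q$ is the image of a ball in complex hyperbolic space under a local isometry. So it is totally bounded. Hence, for every $q$, the ball of radius $r(q)+2\varepsilon$ is covered by finitely many balls of radius $3\varepsilon$.

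By (∗), (11) and connectedness, the image under $\psi$ of the $\varepsilon/2$-ball about $q$ is bounded. By equivariance and compactness of $\mathbb P(V)$, the images of all $\varepsilon/4$-balls are uniformly bounded. Subdividing geodesics gives a constant $\kappa$ with
$$\operatorname{diam}\big(\psi(q)\cup\psi(q')\big)\le \kappa\,d(q,q')+\kappa .$$

**Hyperbolicity.** We follow the coning-off argument of Kapovich and Rafi [KR]. By the criterion of Masur–Schleimer and Bowditch [Bo2, Proposition 3.1], a connected graph is hyperbolic if there are connected subgraphs $\mathcal L(A,A')$ containing $A$ and $A'$ such that:

1. the triangles they form are uniformly slim;
2. $\mathcal L(A,A')$ has uniformly bounded diameter when $d_\Gamma(A,A')\le1$.

Choose points $q_A\in C_A$. Let $\mathcal L(A,A')$ be the $\lceil\kappa+1\rceil$-neighbourhood of $\psi([q_A,q_{A'}])$. It is connected. Condition 1 holds because $Q$ is hyperbolic and $\psi$ is coarsely Lipschitz.

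For condition 2, choose $q\in C_A\cap C_{A'}$. The geodesic $[q_A,q_{A'}]$ is uniformly close to $[q_A,q]\cup[q,q_{A'}]$, which lies in $C_A\cup C_{A'}$. So its image under $\psi$ is uniformly close to $\{A,A'\}$. This proves part (1).

**Classification of elements.** Passing to a power, let $g\in P$. Suppose first that $g$ moves some point by less than $\varepsilon$. Then $gN_q\cap N_q\neq\emptyset$ for some $q$, so $g\in B_q\langle\tau\rangle$. If $B_q=1$, then $g$ is central and fixes every vertex. Otherwise $g$ normalizes each irreducible factor of $B_q$.

In the remaining case $g$ has positive translation length. Since $Q$ is complete and CAT(−1), $g$ has an axis. Suppose that the projections of the sets $C_A$ to the axis have uniformly bounded diameter. Adjacent vertices have intersecting projections, by Lemma 7.1. So $d_\Gamma(A,g^kA)$ grows linearly in $k$, and $g$ is loxodromic on $\Gamma$.

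Suppose instead that the projections are not uniformly bounded, and let $q$ be any point of the axis. In a CAT(−1) space, a convex set with sufficiently long projection to a line stays arbitrarily close to an arbitrarily long segment of that line. So, for each $k$, some $C_A$ meets $k+1$ consecutive translates $g^jN_q$. It follows that
$$I_k=\bigcap_{j=0}^k g^jB_qg^{-j}\ne1\qquad\text{for all }k.\tag{12}$$

The $I_k$ are parabolic, by [GM, Theorem 1.2] and [Ga]. Their ranks stabilize, so $I_k=I_{k+1}\subset gI_kg^{-1}$ for some $k$. Equality of ranks shows that $g$ normalizes $I_k$. It permutes the irreducible factors of $I_k$, so a power of $g$ fixes a vertex. This proves part (2).

**Existence of loxodromics.** If the axis of $g$ contains a nonsingular point $q$, then $B_q=1$ and (12) fails. So $g$ is loxodromic on $\Gamma$. It remains to find such an axis.

Geodesics in $Q$ extend to lines, so $\partial Q$ is infinite. By coboundedness it is the limit set of $P$. The group $P$ is generated by meridians, and each meridian fixes a point of $Q$. If $P$ fixed a point of $\partial Q$, it would therefore preserve a Busemann function, contradicting coboundedness.

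For an action with infinite limit set and no fixed point at infinity, the endpoint pairs of hyperbolic elements are dense among pairs of limit points [Ha, Theorems 2.7 and 2.9]. Take a line through a nonsingular point. Since $Q$ is CAT(−1), an axis whose endpoints are close enough to those of this line also contains a nonsingular point. This proves part (3). ∎
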